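# Descent through Simple Layers and the Inverse Galois Problem in Small Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the degree of a number field over which a finite group $G$ is a Galois group in terms of its non-abelian composition factors. There is no splitting hypothesis and no condition on the abelian factors. If the non-abelian factors lie in a fixed finite set of alternating groups, sporadic groups and groups of Lie type over prime fields, the degree is polylogarithmic in $|G|$. It is bounded when the non-solvable length of $G$ is bounded. For solvable $G$ this is Shafarevich's theorem.

The solvable layers of $G$ are handled by Demeio's solvable descent. For the other layers we prove a fibration theorem that holds up to a cyclic extension of the ground field. The degree of that extension does not depend on the number of simple factors in the layer.

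## 1. Introduction

Let $d(G)$ be the least degree of a number field over which the finite group $G$ is a Galois group. Let $\lambda(G)$ be the *non-solvable length* of $G$ [KS]. This is the least number of non-solvable factors in a normal series whose factors are solvable or products of non-abelian simple groups.

**Theorem 1.1.** *Let $\mathcal S$ be a finite set of simple groups, each of them alternating, sporadic, or of Lie type over a prime field. There are a number field $K$ and an integer $e$ with the following property. Every finite group $G$ whose non-abelian composition factors lie in $\mathcal S$ is a Galois group over an extension of $K$ of degree at most $e^{\lambda(G)}$.*

*If all groups in $\mathcal S$ are alternating or sporadic, one can take $e=2$. If $\mathcal S$ is empty, one can take $K=\mathbb Q$.*

The simple factors may occur with any multiplicity, and the extensions between the layers of $G$ are arbitrary. For instance, the groups of non-solvable length one built from cyclic groups and the 26 sporadic groups are all Galois groups over extensions of degree at most two of a single number field.

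**Corollary 1.2.** *For $\mathcal S$ as above and $G$ non-solvable, $d(G)\le c\,(\log|G|)^{c}$, where $c$ depends only on $\mathcal S$. In the alternating and sporadic case, $d(G)\le c\sqrt{\log|G|}$.*

**The Inverse Galois Problem for composite groups.** One expects $d(G)=1$ for every $G$. A basic difficulty is that realizing the composition factors of $G$ does not realize $G$. The non-split embedding problems between the layers have local and global obstructions. The following results are known.

- For solvable $G$, Shafarevich [Sha] proved $d(G)=1$. Demeio [Dem] recently solved the Grunwald problem for these groups up to the Brauer–Manin obstruction, extending the supersolvable case of Harpaz and Wittenberg [HW20].
- Boughattas and Neftin [BN] treated the Grunwald problem for certain families with non-abelian factors $A_5$ and $\mathrm{PSL}_2(\mathbb F_7)$.
- Matzat's GAR-realizations [MM, Chapter IV] allow one to pass from simple to composite groups over $\mathbb Q^{\mathrm{ab}}$. There the obstructions vanish because the cohomological dimension is one. The argument does not bound the degree of the number field used.
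- If $G$ has $r$ generators, Riemann's existence theorem and Hilbert's irreducibility theorem give $d(G)\le |G|^r$.

Theorem 1.1 is a special case of a result on all finite groups. In Section 2 we define an integer $i(G)$. It is a product over the non-abelian composition factors $S$, and the factor for $S$ is at most $|\mathrm{Out}(S)|$. That factor is $1$ when the group of outer automorphisms of $S$ induced by $G$ embeds in $\mathrm{PGL}_2(\mathbb C)$, for example when it is cyclic or dihedral.

**Theorem 1.3.** *For every finite set $\mathcal S$ of non-abelian simple groups there are a number field $K$ and an integer $e$ with the following property. Every finite group $G$ whose non-abelian composition factors lie in $\mathcal S$ is a Galois group over an extension of $K$ of degree at most $e^{\lambda(G)}\,i(G)$.*

We deduce this from solvable descent and the following fibration theorem.

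**Theorem 1.4 (Fibration Theorem).** *Let $k$ be a number field containing $\mu_e$, and let $\Delta\in k[t_1,\dots,t_n]$ be square-free. Put $U=\{\Delta\neq0\}$, and let $U^\circ\subset\mathbb A^n_k$ be the complement of the singular locus of $\{\Delta=0\}$.*

*Let $X$ be a normal, quasi-projective, geometrically integral variety, and let $f:X\to U^\circ$ be a morphism with rationally connected generic fiber. Assume that the normalization of the pullback of $X$ to the cover $\{y^e=\Delta\}$ of $U^\circ$ is smooth over that cover, with geometrically integral fibers.*

*Let $(x_v)\in X_U(k_\Omega)^{\mathrm{Br}_{ur}}$, and let $\Sigma$ be a finite set of places. Then there exist:*

- *a point $u\in U(k)$;*
- *a cyclic extension $k'/k$ of degree dividing $e$, completely split at $\Sigma$;*
- *a point of $(X_u\otimes k')(k'_\Omega)^{\mathrm{Br}_{ur}}$ whose components above each $v\in\Sigma$ are arbitrarily close to $x_v$.*

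**The fibration method.** Consider a layer $S^m$ of $G$ whose factors are permuted by the part of $G$ already realized. To realize it, one specializes an $S$-cover of the line at a point of a field $E$ of degree $m$, and takes the $m$ conjugates of the resulting extension.

At a prime where one conjugate ramifies, the solubility of the later embedding problems depends on the Frobenius elements of the other conjugates. These are non-abelian analogues of the spin symbols in [Dem], and we do not control them. Geometrically, the fibration that parametrizes the later layers may have non-split fibers along a divisor whose degree grows with $m$.

We remove the ramification instead. Adjoining an $e$-th root of the equation of the *whole* divisor does this for all $m$ conjugates at once. This use of Abhyankar's lemma is classical in the construction of unramified extensions.

The base change must not create a Brauer–Manin obstruction for the later layers. We therefore make it geometrically, before specializing, and take the Weil restriction along it. The new fibration has only split fibers in codimension one, so a theorem of Harari applies. A diagonal map carries the given Brauer–Manin point to it.

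**What is not proved.** We do not realize these groups over a fixed number field, and we do not solve their Grunwald problem. The only local condition we impose is complete splitting. Under a conjecture of Harpaz and Wittenberg the factor $e^{\lambda(G)}$ can be removed (Remark 8.3).

**Outline of the paper.** Section 2 fixes notation. Section 3 states a stronger variant of Theorem 1.3. Section 4 recalls the results of Demeio, Harari and Ekedahl that we use, and Section 5 proves Theorem 1.4. Section 6 attaches a curve to each almost simple group, and so defines $K$ and $e$. Section 7 assembles these curves into a tower of rationally connected varieties, and Section 8 descends that tower one layer at a time. Two group-theoretic facts are in the appendix.

**Concept map.**

$$
\begin{array}{ccccc}
\text{Harari's theorem} & \longrightarrow & \text{Theorem 1.4} & &\\
& & \downarrow & &\\
\text{Solvable descent} & \longrightarrow & \text{Theorem 3.1} & \longleftarrow & \text{Curves (Section 6)}\\
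& & \downarrow & &\\
& & \text{Theorems 1.1 and 1.3} & \longrightarrow & \text{Corollary 1.2}
\end{array}
$$

## 2. Notation and terminology

### 2.1. Groups

Let $A$ be an almost simple group with socle $S$. Among the normal subgroups $A^0$ of $A$ that contain $S$ and for which $A/A^0$ embeds in $\mathrm{PGL}_2(\mathbb C)$, fix one of least order. Put $i(A)=[A^0:S]$.

Let $S_1\times\dots\times S_m$ be a non-abelian chief factor of $G$. We write $\mathrm{Aut}_G(S_j)$ for the image in $\mathrm{Aut}(S_j)$ of the stabilizer of $S_j$ in $G$. Define
$$i(G)=\prod i\bigl(\mathrm{Aut}_G(S_j)\bigr),$$
where the product runs over the simple factors of all non-abelian factors in a chief series. By the Jordan–Hölder theorem for groups with operators, it does not depend on the series.

### 2.2. Varieties and twists

Varieties are quasi-projective. A variety is *rationally connected* if it is geometrically integral and a smooth projective model of it is geometrically rationally connected. This property passes to products and to quotients by finite groups. By [GHS], it also holds for the total space of a fibration whose base and generic fiber are rationally connected.

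We write $\Gamma_k$ for the absolute Galois group of $k$. Suppose a finite group $G$ acts on a $k$-variety $X$. A homomorphism $\varphi:\Gamma_k\to G$ then defines a twist $X^\varphi$.

Let $G'\subset G$ be a subgroup and $Z$ a $G'$-variety. The *coinduced* variety is
$$\mathrm{Map}_{G'}(G,Z)=\{w:G\to Z\ :\ w(\gamma x)=\gamma w(x)\text{ for all }\gamma\in G'\}.$$
It is isomorphic to $Z^{[G:G']}$, and $G$ acts on it by right translation. Suppose $\rho:\Gamma_k\to G$ is surjective, and let $k''$ be the fixed field of $\rho^{-1}(G')$. Evaluation at $1$ induces an isomorphism
$$\mathrm{Map}_{G'}(G,Z)^\rho\cong R_{k''/k}\bigl(Z^{\rho|\Gamma_{k''}}\bigr).\tag{2.1}$$

Given a $G$-torsor over $X$, a point of $X(k_v)$ defines a homomorphism $\Gamma_{k_v}\to G$ up to conjugacy. We call it the *monodromy* of the point. It is locally constant on $X(k_v)$.

### 2.3. The Brauer–Manin pairing

Let $X$ be a smooth geometrically integral variety over a number field $k$. Put $X(k_\Omega)=\prod_vX(k_v)$, with the product topology. The points orthogonal to the unramified Brauer group form the subset $X(k_\Omega)^{\mathrm{Br}_{ur}}$. We call them *Brauer–Manin points*. We use three standard facts; see [CTS].

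**(B1)** If $X$ is rationally connected, then $\mathrm{Br}_{ur}X$ is finite modulo constants. Each of its elements is constant on $X(k_v)$ for almost all $v$. A Brauer–Manin point may therefore be changed freely outside a fixed finite set of places. It may also be moved slightly into any dense Zariski open subset.

**(B2)** A morphism of smooth geometrically integral varieties sends Brauer–Manin points to Brauer–Manin points. Indeed, it extends to suitable smooth compactifications.

**(B3)** A Brauer–Manin point of $R_{k'/k}Y$ is a Brauer–Manin point of $Y$. To see this, pull a class in $\mathrm{Br}_{ur}Y$ back to $(R_{k'/k}Y)\otimes k'$ and corestrict it to $k$.

## 3. A stronger variant

Fix a finite set $\mathcal S$ of non-abelian simple groups. In Section 6 we attach to it a number field $K$ and an integer $e$.

**Theorem 3.1.** *Let $G$ be a finite group whose non-abelian composition factors lie in $\mathcal S$. Let $k_0$ be a finite extension of $K$, and let $\Sigma$ be a finite set of places of $k_0$. Then there are finite extensions $L/k/k_0$ such that:*

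1. *$L/k$ is Galois with group $G$;*
2. *$[k:k_0]\le e^{\lambda(G)}\,i(G)$;*
3. *every place of $\Sigma$ splits completely in $L$.*

**Proposition 3.2.** *Theorem 3.1 implies Theorems 1.1 and 1.3 and Corollary 1.2.*

*Proof.* Theorem 1.3 is the case $k_0=K$. In the setting of Theorem 1.1 we have $i(G)=1$ by Lemma A.1. The special values of $e$ and $K$ are given in Section 6. Finally, Lemma A.2 gives
$$e^{\lambda(G)}\le(\log|G|)^{\log e/\log4}$$
for non-solvable $G$, which proves the corollary. ∎

## 4. Descent and split fibrations

Let $X$ be a smooth geometrically integral variety over a number field $k$. A *finite descent type* on $X$ is a connected finite étale cover $\bar Y\to X_{\bar k}$ such that $\bar Y$ is Galois over $X$. It is *solvable* if $\mathrm{Aut}(\bar Y/X_{\bar k})$ is solvable.

A *torsor of type $\bar Y$* is a cover $Y\to X$ that becomes isomorphic to $\bar Y$ over $\bar k$. These torsors are the quotients of $\bar Y$ by the sections of $\mathrm{Aut}(\bar Y/X)\to\Gamma_k$.

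**Theorem 4.1 (Demeio's solvable descent [Dem, Section 4]).** *If $\bar Y$ is a rationally connected solvable descent type on $X$, then*
$$X(k_\Omega)^{\mathrm{Br}_{ur}}=\overline{\bigcup_{f:Y\to X}f\bigl(Y(k_\Omega)^{\mathrm{Br}_{ur}}\bigr)},$$
*where $f$ runs over the torsors of type $\bar Y$.*

The next result is due to Harari [Har94, Har97].

**Theorem 4.2 (Harari).** *Let $U^\circ\subset\mathbb A^n_k$ be open, with complement of codimension at least $2$. Let $X\to U^\circ$ be smooth and surjective, with geometrically integral fibers and rationally connected generic fiber. Then for every dense open $U_1\subset U^\circ$,*
$$X(k_\Omega)^{\mathrm{Br}_{ur}}=\overline{\bigcup_{u\in U_1(k)}X_u(k_\Omega)^{\mathrm{Br}_{ur}}}.$$

*Proof.* For $n=1$, compactify $X$ over $\mathbb P^1$. Only the fiber at infinity can be non-split. The statement in this form is then contained in [HW16, Section 9], and (B1) allows us to return to $X$.

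For $n>1$, project to the first coordinate. No hyperplane lies in the complement of $U^\circ$. Hence $X\to\mathbb A^1$ is smooth and surjective with geometrically integral fibers. Its generic fiber is rationally connected by [GHS]. For all but finitely many $t\in k$, the part of $X$ over the hyperplane $t_1=t$ satisfies the hypotheses in dimension $n-1$, and $U_1$ meets that hyperplane. Apply the case $n=1$, and then induct. ∎

Surjectivity of Galois representations will come from Ekedahl's argument [Eke].

**Lemma 4.3.** *Let $X$ be smooth and rationally connected, and let $\tilde X\to X$ be a connected torsor under a finite constant group $G$. Let a Brauer–Manin point of $X$ and a finite set of places $\Sigma$ be given. One can change the point at finitely many places outside $\Sigma$ so that it remains a Brauer–Manin point, and so that the images of its monodromies at those places meet every conjugacy class of $G$.*

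*Proof.* Let $k_1$ be the algebraic closure of $k$ in the function field of $\tilde X$, and let $g\in G$. By Chebotarev's theorem there are infinitely many places $v$ whose Frobenius in $\mathrm{Gal}(k_1/k)$ is the image of $g$.

For large such $v$, the twist by $g$ of the reduction of $\tilde X$ has a geometrically integral component over the residue field. The Lang–Weil estimates and Hensel's lemma give a point of $X(k_v)$ whose monodromy is unramified, with Frobenius conjugate to $g$. Choose distinct large places for the different $g$, and use (B1). ∎

By Jordan's lemma, a subgroup of $G$ that meets every conjugacy class is $G$ itself.

## 5. Proof of the Fibration Theorem

We keep the notation of Theorem 1.4. The hypothesis implies that $X_U\to U$ is smooth.

**Step 1: the cover.** By weak approximation, choose $c\in k^*$ such that $c\,\Delta(f(x_v))$ is an $e$-th power in $k_v$ for every $v\in\Sigma$. Let
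$$\tilde U=\{y^e=c\,\Delta\}\longrightarrow U^\circ .$$
This map is finite and flat of degree $e$. Let $\tilde X$ be the normalization of $X\times_{U^\circ}\tilde U$. Over $\bar k$ the constant $c$ disappears. The hypothesis therefore shows that $\tilde X\to\tilde U$ is smooth with geometrically integral fibers.

**Step 2: Weil restriction.** Put
$$X'=R_{\tilde U/U^\circ}(\tilde X).$$
Since $\tilde X$ is quasi-projective and smooth over $\tilde U$, the scheme $X'$ exists and is smooth over $U^\circ$ [BLR, Section 7.6]. Let $u$ be a geometric point of $U^\circ$, with field $\kappa$.

- If $\Delta(u)\ne0$, then $X'_u\cong(X_u)^e$.
- If $\Delta(u)=0$, then $X'_u$ is the Weil restriction along $\kappa[y]/(y^e)$ of a smooth scheme with integral special fiber. It is an iterated affine-space bundle over that special fiber.

So all geometric fibers are non-empty and integral. The generic fiber is rationally connected. As $\Delta$ is square-free, the complement of $U^\circ$ has codimension at least $2$. Thus Theorem 4.2 applies to $X'\to U^\circ$.

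**Step 3: the diagonal.** Over $U$ we have $\tilde X=X\times_U\tilde U$. Adjunction gives a diagonal morphism $\delta:X_U\to X'$. By (B2), $(\delta(x_v))$ is a Brauer–Manin point of $X'$.

Theorem 4.2 now gives $u\in U(k)$ and a Brauer–Manin point $(x'_v)$ of $X'_u$, with $x'_v$ arbitrarily close to $\delta(x_v)$ for $v\in\Sigma$.

**Step 4: conclusion.** Put $k'=k\bigl((c\,\Delta(u))^{1/e}\bigr)$. Since $\mu_e\subset k$, this is a cyclic extension of degree dividing $e$. The fiber $\tilde U_u$ is a disjoint union of copies of $\mathrm{Spec}\,k'$. Hence $X'_u$ is a product of copies of $R_{k'/k}(X_u\otimes k')$. Project to one factor. By (B2) and (B3), we obtain a Brauer–Manin point of $X_u\otimes k'$.

Let $v\in\Sigma$. By the choice of $c$, the cover $\tilde U$ has $e$ disjoint analytic sections over a neighbourhood of $f(x_v)$ in $U(k_v)$. We may assume that $u$ lies in this neighbourhood, so $v$ splits completely in $k'$. Evaluation along each section is a continuous map from a neighbourhood of $\delta(x_v)$ to $X(k_v)$, and it sends $\delta(x_v)$ to $x_v$. All the components above $v$ are therefore close to $x_v$. ∎

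## 6. Curves

**Lemma 6.1.** *Let $A$ be an almost simple group with socle $S$. There is a smooth projective connected curve $C_A$ over $\bar{\mathbb Q}$, with a faithful action of $A$, such that $C_A/A^0$ has genus $0$.*

*If $S$ is alternating or sporadic, one can arrange that all ramification indices of $C_A\to C_A/A^0$ divide $2$.*

*Proof.* Let $O=A/A^0$ act faithfully on $\mathbb P^1$. The cover $\mathbb P^1\to\mathbb P^1/O$ has branch cycles $o_1,\dots,o_r$, which generate $O$ and have product $1$. Here $r=0$ if $O$ is trivial. Lift them to $a_1,\dots,a_r\in A$. Choose generators $s_1,\dots,s_h$ of $A^0$ such that
$$a_1\cdots a_r\,s_1\cdots s_h=1 .$$
Riemann's existence theorem gives a connected $A$-cover $C_A\to\mathbb P^1$ over $\bar{\mathbb Q}$ with these branch cycles. The $O$-cover $C_A/A^0$ has branch cycles $o_1,\dots,o_r,1,\dots,1$. It has genus $0$ by the Riemann–Hurwitz formula.

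Now let $S$ be alternating or sporadic. Then $A^0=S$, and $O$ is a subgroup of $(\mathbb Z/2)^2$. Every non-trivial coset of $S$ in $A$ contains an element of order $2$, except the coset of $A_6$ in $M_{10}$, which contains one of order $4$ [Atlas]. Take these elements for the $a_j$.

The group $S$ is generated by its involutions. Write $(a_1\cdots a_r)^{-1}$ as a product of involutions of $S$, and append pairs $(s,s)$ of involutions until they generate $S$. Every inertia group then meets $S$ in a group of order at most $2$. ∎

**Definition of $K$ and $e$.** There are finitely many almost simple groups $A$ with socle in $\mathcal S$. Fix a curve $C_A$ for each.

Let $e$ be the least common multiple of the ramification indices of the maps $C_A\to C_A/A^0$. Let $K$ be a number field containing $\mu_e$ over which the following are defined for every $A$: the curve $C_A$, the action of $A$, and a point of $C_A$ with trivial stabilizer.

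If $\mathcal S$ is empty we take $K=\mathbb Q$. If its members are alternating or sporadic, then $e$ divides $2$.

## 7. A tower of varieties

Let $G$ be as in Theorem 3.1, and put $\lambda=\lambda(G)$. Choose normal subgroups
$$G=G_0\supset N_0\supset G_1\supset N_1\supset\dots\supset G_\lambda\supset N_\lambda=1$$
such that each $G_j/N_j$ is solvable and each $N_j/G_{j+1}$ is a product of non-abelian simple groups.

By descending induction on $j$ we construct smooth rationally connected $K$-varieties $X_j$ and $Z_j$. The group $G/N_j$ acts on $X_j$, and $G/G_j$ acts on $Z_j$. For each field $F$ that is a completion of a finite extension of $K$, we also define a set of *split* $F$-points.

Start with $X_\lambda=\mathrm{Spec}\,K$, whose only point is declared split.

### 7.1. A solvable layer

Suppose $X_j$ is given. Let $V_j$ be the open subset of the regular representation of $G/N_j$ on which the action is free. Put
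$$Z_j=(X_j\times V_j)\big/(G_j/N_j).$$
This variety is smooth and rationally connected, and $G/G_j$ acts on it. An $F$-point of $Z_j$ is *split* if it is the image of an $F$-point of $X_j\times V_j$ whose first coordinate is split.

### 7.2. A non-abelian layer

Suppose $Z_{j+1}$ is given. Write
$$\bar G=G/G_{j+1},\qquad H=N_j/G_{j+1}=S_1\times\dots\times S_m,\qquad A_l=\mathrm{Aut}_G(S_l).$$

**Enlarging the layer.** Choose one index $l$ in each $G$-orbit of simple factors, and transport $A_l^0$ to the other factors in that orbit. This is well defined because $A_l^0$ is normal in $A_l$. Put
$$\hat H=A_1^0\times\dots\times A_m^0\subset\mathrm{Aut}(H).$$

The center of $H$ is trivial, so $\bar G$ embeds in $\mathrm{Aut}(H)\times G/N_j$. Its image normalizes $\hat H\times1$ and meets it in $H$. Let $\hat G=\hat H\,\bar G$. Then
$$\hat G/\hat H=G/N_j,\qquad i_j:=[\hat G:\bar G]=\prod_l i(A_l).$$
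The product of all the $i_j$ is $i(G)$. In the setting of Theorem 1.1 we simply have $\hat H=H$ and $\hat G=\bar G$.

**The base.** For each chosen index $l$, the stabilizer $\hat G_l$ of $S_l$ in $\hat G$ acts on $C_{A_l}$ through $A_l$. Let $C$ be the product of the coinduced varieties $\mathrm{Map}_{\hat G_l}(\hat G,C_{A_l})$ over the chosen indices.

Thus $C$ is a $\hat G$-variety isomorphic to $C_{A_1}\times\dots\times C_{A_m}$, and $\hat H$ acts on it coordinate by coordinate. The quotient $P=C/\hat H$ is geometrically $(\mathbb P^1)^m$. The cover $C\to P$ is branched along a divisor, with ramification indices dividing $e$. Let $C^\circ\subset C$ be the locus where $\hat H$ acts freely.

**The fiber.** Put
$$W=\mathrm{Map}_{\bar G}(\hat G,Z_{j+1}),\qquad X_j=(C^\circ\times W)/\hat H .$$
The variety $X_j$ is smooth, and $G/N_j$ acts on it. It fibers over an open subset of $P$ with geometric fibers isomorphic to $W$. It is therefore rationally connected.

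An $F$-point of $X_j$ is *split* if it is the image of an $F$-point $(c,w)$ of $C^\circ\times W$ such that all the values of $w$ are split.

**Lemma 7.1.** *The split points form open $G$-stable subsets of $X_j(F)$ and $Z_j(F)$. Each $X_j$ and each $Z_j$ has a $K$-point that is split over every $F$.*

*Proof.* Use descending induction on $j$. The quotient maps above are étale and equivariant, hence open on $F$-points. This gives the first statement. The second holds because $V_j(K)$ and $C^\circ(K)$ are non-empty. ∎

## 8. Proof of Theorem 3.1

In this section $k$ is a finite extension of $k_0$ in which every place of $\Sigma$ splits completely. We also write $\Sigma$ for the set of places of $k$ above $\Sigma$.

Call a homomorphism $\varphi:\Gamma_k\to G/G_j$ *good* if:

- it is surjective;
- it is trivial on the decomposition groups at $\Sigma$;
- the twist $Z_j^\varphi$ has a Brauer–Manin point whose components at $\Sigma$ are split.

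The last condition makes sense by the second one and Lemma 7.1. Define good homomorphisms $\psi:\Gamma_k\to G/N_j$ in the same way, using $X_j^\psi$.

**Proposition 8.1 (Solvable layers).** *A good homomorphism $\varphi:\Gamma_k\to G/G_j$ lifts to a good homomorphism $\psi:\Gamma_k\to G/N_j$.*

*Proof.* Put $Y=X_j\times V_j$, and let $k_\varphi$ be the field cut out by $\varphi$. Since $\varphi$ is surjective,
$$Y\otimes k_\varphi\longrightarrow Z_j^\varphi$$
is a connected torsor under $G/N_j$. Apply Lemma 4.3 to it and to the given Brauer–Manin point. Let $\Sigma'$ be the set of places at which the point is changed.

The cover $Y_{\bar k}\to Z_j^\varphi$ is Galois with group $(G/N_j)\times_{G/G_j}\Gamma_k$. It is a rationally connected descent type, and its geometric group $G_j/N_j$ is solvable. The torsors of this type are the twists $Y^\psi$, where $\psi$ runs over the lifts of $\varphi$.

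By Theorem 4.1, some $Y^\psi$ has a Brauer–Manin point whose image is close to ours at $\Sigma\cup\Sigma'$. A point in the image of $Y^\psi(k_v)$ has monodromy $\psi|\Gamma_{k_v}$. The conditions at $\Sigma'$ therefore show that $\psi$ is surjective.

At $\Sigma$ the image is still a split point. So $\psi$ is trivial there, and our local point of $Y$ is a $G$-translate of a point with split first coordinate. Project to $X_j^\psi$ and use (B2). ∎

**Proposition 8.2 (Non-abelian layers).** *Let $j<\lambda$, and let $\psi:\Gamma_k\to G/N_j$ be good. Then there are an extension $k''/k$ of degree at most $e\,i_j$, completely split at $\Sigma$, and a good homomorphism $\varphi:\Gamma_{k''}\to G/G_{j+1}$.*

*Proof.* We use the notation of Section 7.2. Let $k_\psi$ be the field cut out by $\psi$. Then
$$(C^\circ\times W)\otimes k_\psi\longrightarrow X_j^\psi$$
is a connected $\hat G$-torsor. Apply Lemma 4.3 to it. Let $(x_v)$ be the resulting Brauer–Manin point, and let $\Sigma'$ be the set of places at which it was changed.

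*The base is rational.* The variety $P^\psi$ is a form of $(\mathbb P^1)^m$, so it is a product of Weil restrictions of conics. It has points over every completion, namely the images of the $x_v$. By the Hasse principle, all these conics are projective lines. Hence $P^\psi$ contains $\mathbb A^m_k$ as a dense open subset.

Let $\Delta$ be a square-free equation of the branch divisor of $C\to P$ in $\mathbb A^m_k$. Define $U$ and $U^\circ$ as in Theorem 1.4. Let $X$ be the part of the normal variety $\bigl((C\times W)/\hat H\bigr)^\psi$ that lies over $U^\circ$. Then $X_U$ is open in $X_j^\psi$. By (B1) we may assume that $(x_v)$ lies in $X_U$.

*Theorem 1.4 applies.* Work over $\bar k$, and let $\tilde U$ be the smooth cover $\{y^e=\Delta\}$ of $U^\circ$. Let $\tilde C$ be the normalization of $C\times_P\tilde U$. The ramification indices of $C\to P$ divide $e$. By Abhyankar's lemma and purity of the branch locus, $\tilde C\to\tilde U$ is an étale $\hat H$-torsor.

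The variety $(\tilde C\times W)/\hat H$ is therefore smooth over $\tilde U$, with all geometric fibers isomorphic to $W$. It is finite over $X\times_{U^\circ}\tilde U$ and agrees with it over $U$. So it is the normalization of $X\times_{U^\circ}\tilde U$, and the hypothesis of Theorem 1.4 holds.

We obtain a point $u\in U(k)$ and an extension $k'/k$ of degree at most $e$, completely split at $\Sigma\cup\Sigma'$. We also obtain a Brauer–Manin point of $X_u\otimes k'$ that is close to $(x_v)$ above $\Sigma\cup\Sigma'$.

*The fiber.* A geometric point of $C$ above $u$ defines a lift $\rho:\Gamma_k\to\hat G$ of $\psi$, and an isomorphism $X_u\cong W^\rho$. For $v\in\Sigma\cup\Sigma'$, the restriction of $\rho$ to $\Gamma_{k_v}$ is the monodromy of $x_v$.

The places of $\Sigma'$ split in $k'$. So $\rho(\Gamma_{k'})$ meets every conjugacy class of $\hat G$, and hence equals $\hat G$. At $\Sigma$ the points $x_v$ are split, so $\rho$ is trivial there.

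Let $k''/k'$ be the fixed field of $\Gamma_{k'}\cap\rho^{-1}(\bar G)$. It has degree $i_j$ over $k'$ and is completely split at $\Sigma$. The restriction $\varphi$ of $\rho$ to $\Gamma_{k''}$ is a surjection onto $\bar G=G/G_{j+1}$. By (2.1),
$$X_u\otimes k'\cong R_{k''/k'}\bigl(Z_{j+1}^{\varphi}\bigr).$$
By (B3), $Z_{j+1}^\varphi$ has a Brauer–Manin point. Its components at $\Sigma$ are split, because they come from split points of $X_j$. Thus $\varphi$ is good. ∎

*Proof of Theorem 3.1.* The trivial homomorphism $\Gamma_{k_0}\to G/G_0$ is good, by the rational point of Lemma 7.1. Apply Propositions 8.1 and 8.2 alternately. After $\lambda$ applications of the second and $\lambda+1$ applications of the first, we reach a good homomorphism
$$\Gamma_k\longrightarrow G/N_\lambda=G,\qquad [k:k_0]\le\prod_{j<\lambda}e\,i_j=e^{\lambda}\,i(G).$$
Let $L$ be the field it cuts out. Then $L/k$ has group $G$, and every place of $\Sigma$ splits completely in $L$. ∎

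**Remark 8.3.** Conjecture 9.1 of [HW16] implies the conclusion of Theorem 4.2 for every fibration over $\mathbb P^1$ with rationally connected generic fiber, with no condition on the other fibers. The induction in the proof of Theorem 4.2 extends this to $\mathbb P^n$. One can then take $k'=k$ in Proposition 8.2. Under that conjecture, every group in Theorem 1.1 is a Galois group over $K$ itself, and over each finite extension of $K$.

## Appendix A. Two facts on finite groups

**Lemma A.1.** *If $S$ is alternating, sporadic, or of Lie type over a prime field, then $\mathrm{Out}(S)$ embeds in $\mathrm{PGL}_2(\mathbb C)$.*

*Proof.* For alternating and sporadic groups, $\mathrm{Out}(S)$ is a subgroup of $(\mathbb Z/2)^2$. For groups of Lie type we use [GLS, Theorem 2.5.12].

The outer diagonal automorphisms form a cyclic group, except in untwisted type $D_{2n}$ in odd characteristic, where they form $(\mathbb Z/2)^2$. Outside type $D_4$, the quotient by them has order at most $2$ over a prime field, and the extension splits. The quotient inverts the cyclic group, or interchanges two generators of $(\mathbb Z/2)^2$. So $\mathrm{Out}(S)$ is cyclic or dihedral. In type $D_4$, twisted or not, it is a subgroup of $S_4$.

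The derived groups of the small non-simple groups of Lie type have outer automorphism group $\mathbb Z/2$, $\mathbb Z/3$ or $(\mathbb Z/2)^2$. All the groups listed embed in $\mathrm{PGL}_2(\mathbb C)$. ∎

Bounds of the following kind are well known; we include a proof.

**Lemma A.2.** *If $G$ is not solvable, then $4^{\lambda(G)}\le\log|G|$.*

*Proof.* Non-solvable length is subadditive in extensions. For a subdirect product it is at most the largest length of a factor.

Suppose a group $Q\neq1$ has trivial solvable radical, and its socle has $r$ simple factors. By Schreier's conjecture, which is a consequence of the classification, the kernel of the action of $Q$ on these factors is solvable modulo the socle. So if $Q'\subset S_r$ is the image of this action,
$$\lambda(Q)\le1+\lambda(Q').\tag{A.1}$$

We show by induction on $m$ that $4^{\lambda(Q)}\le m$ for every $Q\subset S_m$.

- If $Q$ is intransitive, apply induction to its orbits.
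- If $Q$ is transitive with $a>1$ blocks of size $b>1$, apply induction to the action on the blocks and to the restrictions of its kernel to each block. This gives $4^{\lambda(Q)}\le ab$.
- If $Q$ is primitive with a non-trivial abelian normal subgroup, it has the same length as a point stabilizer. That stabilizer acts on $m-1$ points.
- Otherwise (A.1) applies. Every non-abelian simple group contains $(\mathbb Z/2)^2$, so $S_m$ contains $(\mathbb Z/2)^{2r}$. This forces $m\ge4r$. Hence $4^{\lambda(Q)}\le4r\le m$.

Now apply (A.1) to the quotient of $G$ by its solvable radical. We get $4^{\lambda(G)}\le4r$, where $60^r\le|G|$. Since $\log60>4$, the lemma follows. ∎
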